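\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\TT}{\mathbb{T}}\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calO}{\mathcal{O}}\newcommand{\calF}{\mathcal{F}}\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}\newcommand{\calY}{\mathcal{Y}}\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calD}{\mathcal{D}}\newcommand{\Dsh}{\mathscr{D}}
\newcommand{\Cer}{\mathrm{Cer}}\newcommand{\AJ}{\mathrm{AJ}_p}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\fp}{\mathrm{fp}}\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Res}{\mathrm{Res}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\End}{\mathrm{End}}
\newcommand{\eps}{\varepsilon}\newcommand{\pair}[2]{\langle #1,#2\rangle}

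\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Ceresa cycles of Kummer covers and a finiteness property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ceresa cycle of a very general curve of genus at least three has infinite order modulo algebraic equivalence, but this is hard to decide for a given curve.
In this paper, we consider all Kummer covers of an arbitrary fixed complex curve, and prove that only finitely many of those of gonality at least three have torsion Ceresa cycle modulo algebraic equivalence.
This applies to the abelian covers of the projective line with any fixed branch locus, and to the curves $y^d=f(x)$ with any fixed $f$.

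The proof treats the exponents of a cover as parameters of a single holonomic $\Dsh$-module.
We combine a non-splitting theorem for its Mellin transform with the action of Frobenius on the exponents.
\end{abstract}

\section{Introduction}

In this paper, we prove a finiteness theorem for curves with torsion Ceresa cycle among covers of unbounded degree.

Let $X$ be a smooth projective complex curve, mapped to its Jacobian $J$ by a base point.
The Ceresa cycle is $\Cer(X)=[X]-[-1]_*[X]$.
Its class modulo algebraic equivalence is independent of the base point, and we say that $\Cer(X)$ is \emph{torsion} if this class has finite order.
It is torsion if $X$ has gonality at most two.
G.\ Ceresa proved that it has infinite order for a very general curve of genus at least three \cite{Ce}.

The problem of deciding the order for explicit covers of the line goes back to B.\ Harris \cite{Ha} and S.\ Bloch \cite{Bl}, who settled the Fermat quartic.
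K.\ Kimura \cite{Ki} and N.\ Otsubo \cite{Ot} treat further Fermat curves and quotients by a computation for each degree; Otsubo obtains algebraic non-triviality in degrees $4\leq N\leq 1000$.
P.\ Eskandari and V.\ K.\ Murty prove infinite order modulo \emph{rational} equivalence for Fermat curves whose degree has a prime factor larger than $7$ \cite{EM}.
In the other direction, the non-hyperelliptic curves $y^3=x^4+x$ and $y^3=x^4+1$ have torsion Ceresa cycle, by Beauville--Schoen \cite{BS} and Lilienfeldt--Shnidman \cite{LS}.
Both are abelian covers of the line branched at three points, and the computations in \cite{LS} suggest that such examples are scarce.

Other recent results concern torsion loci in algebraic families \cite{KT,BDDS}, or detect the cycle through semistable reduction \cite{SS}.
Covers with a fixed branch locus have unbounded genus and no moduli, and we make no assumption on their bad reduction.

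Let us state the results.
Let $U$ be a smooth connected complex curve.
A \emph{Kummer cover} of $U$ is the smooth projective curve with function field $\CC(U)(f_1^{1/d},\ldots,f_r^{1/d})$, for some $d,r\geq1$ and $f_j\in\calO(U)^\times$.
Covers are counted up to isomorphism over $U$.

\begin{theorem}\label{thm:main}
Only finitely many Kummer covers of $U$ have both gonality at least three and torsion Ceresa cycle.
\end{theorem}

Every connected abelian \'etale cover of an open subset of $\mathbb{P}^1$ is a Kummer cover. Hence we obtain

\begin{corollary}
Fix a finite subset of $\mathbb{P}^1(\CC)$.
Among the non-hyperelliptic abelian covers of genus at least three unramified outside this set, all but finitely many have Ceresa cycle of infinite order modulo algebraic equivalence.
\end{corollary}

The Fermat curves and their quotients form the case of three branch points.
For a single tower, the hypothesis can be read off from the function.

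\begin{theorem}\label{thm:tower}
Let $C$ be a smooth projective complex curve and $f\in\CC(C)$ a function of degree at least three which is not a proper power.
Then, for all sufficiently large $d$, the curve with function field $\CC(C)(f^{1/d})$ has Ceresa cycle of infinite order modulo algebraic equivalence.
\end{theorem}

If $\deg f\leq2$, every curve in the tower has gonality at most two, so the bound on the degree is optimal.
The theorem applies to $y^d=f(x)$ for any polynomial $f$ of degree at least three which is not a proper power.
Our proof gives no effective bound for the exceptions, and no uniformity in $U$ or $f$.

We shall explain the method.
If $\Cer(X)$ is torsion, the $p$-adic Abel--Jacobi invariant of the modified diagonal of Gross--Schoen \cite{GS} vanishes on triples of holomorphic forms.
This is a $p$-adic version of Harris's criterion.
On a Kummer cover we use forms $t^{\lambda_i}\omega_i$ with $\lambda_1+\lambda_2+\lambda_3=0$.
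The invariant is then a Frobenius-fixed vector in a space $E_\lambda$ whose dimension is independent of the degree of the cover.

The exponent $\lambda$ plays two roles.
As a real vector, it determines which forms are holomorphic.
As a $p$-adic vector, it determines the Frobenius matrix, in accordance with the principle of M.\ Boyarsky and B.\ Dwork \cite{Bo,Dw}.
Thus the natural parameter space is a solenoid, on which Frobenius acts by multiplication by $p$.
An argument of Hopf type shows that, almost everywhere, a vector satisfying the vanishing condition along its backward orbit satisfies it for every real parameter.
The Mellin transform of holonomic $\Dsh$-modules, as in Loeser--Sabbah \cite{LoSa}, shows that such a vector is zero.

Section \ref{sect:prelim} collects facts on the $p$-adic Abel--Jacobi map and difference modules.
The spaces $E_\lambda$ are introduced in Section \ref{sect:triple}, and their Frobenius structure in Section \ref{sect:frob}.
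Section \ref{sect:density} contains the argument on the solenoid.
Theorems \ref{thm:main} and \ref{thm:tower} are deduced in Section \ref{sect:appl}.

\subsection*{Notation and convention}

Curves are smooth and geometrically connected unless stated otherwise, and $\overline{Y}$ is the smooth compactification of $Y$.
We put $\TT=\Gm^m$ and write $\lambda\cdot e$ for the standard inner product.
For a lattice $V$ and a ring $R$, we put $V_R=V\otimes R$.
The $p$-adic valuation is $v_p$.

Whether $\Cer(X)$ is torsion is unaffected by an extension of algebraically closed base fields.
If $X\to X'$ is non-constant, $\Cer(X)$ pushes forward to a non-zero multiple of $\Cer(X')$.
Hence $\Cer(X')$ is torsion if $\Cer(X)$ is.

\section{Preliminary}\label{sect:prelim}

This section provides a criterion for infinite order and a simplicity lemma.

\subsection{$p$-adic Abel--Jacobi map}

Let $F$ be a finite extension of $\QQ_p$ with residue field $\mathbb{F}_q$, and $X$ a smooth projective scheme over $\calO_F$.
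We write $H^i_\dR$ for the cohomology of its generic fiber.

\begin{fact}[\cite{BK,Ne}]
The \'etale Abel--Jacobi class of a null-homologous $1$-cycle $z$ on $X_F$ is the Bloch--Kato exponential of a unique linear form $\AJ(z)$ on $\Fil^2H^3_\dR$.
The exponential is functorial for de Rham representations and compatible with finite extensions of $F$.
On any projective curve over $F$, the Kummer class of a divisor of degree zero is in the image of the exponential.
\end{fact}

We compute $\AJ$ by A.\ Besser's finite polynomial cohomology.
See \cite{Be}, in particular Theorem 1.2 there, and \cite[Sections 2.4 and 3.1]{BLZ}.

\begin{fact}\label{fact:fp}
Let $H^i_\fp(X,n)$ be the limit, over polynomials $R$ whose roots are Weil numbers of weight $i$, of the $i$-th cohomology of the mapping fiber of $R(\varphi)\colon\Fil^nR\Gamma_\dR\to R\Gamma_{\mathrm{rig}}$.
\begin{enumerate}[(i)]
\item There are functorial exact sequences, compatible with cup products,
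\[
0\to H^{i-1}_\dR/\Fil^n\xrightarrow{\iota}H^i_\fp(X,n)\to\Fil^nH^i_\dR\to0,
\]
where $\iota(x)$ is represented by $(0,R(\varphi)x)$.
For a curve, this gives a trace $H^3_\fp(X,2)\simeq F$.
\item Let $z=\sum n_jZ_j$ be null-homologous, with each $Z_j$ a smooth curve over $\calO_F$.
If $\widetilde\omega\in H^3_\fp(X,2)$ lifts $\omega$, then $\AJ(z)(\omega)=\sum n_j\mathrm{tr}(\widetilde\omega|_{Z_j})$.
\item On an affine curve, the product of two classes in $H^1_\fp(\cdot,1)$ represented by $(\omega_i,h_i)$, with $dh_i=P(\varphi)\omega_i$, is represented by $(0,\xi)$ for the polynomial $Q$, with $Q$ and $\xi$ as below.
\end{enumerate}
\end{fact}

Let $\overline Z$ be a smooth projective curve over $\calO_F$ with a section $o$.
Let $Z$ be the complement of a non-empty finite \'etale divisor, and $\varphi$ an overconvergent lift of the $q$-Frobenius on $Z$.
Let $P$ be the characteristic polynomial of $\varphi$ on $H^1_\dR(\overline Z)$, and $Q$ the polynomial whose roots are the products of two roots of $P$, with multiplicity.
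Write $Q(xy)=a(x,y)P(x)+b(x,y)P(y)$.
For holomorphic forms $\omega_1,\omega_2,\omega_3$ on $\overline Z$, choose overconvergent functions $h_i$ with $dh_i=P(\varphi)\omega_i$.
Let $\xi$ be the image under multiplication of
\begin{equation}\label{eq:xi}
a(\varphi\otimes1,1\otimes\varphi)(h_1\otimes\omega_2)-b(\varphi\otimes1,1\otimes\varphi)(\omega_1\otimes h_2).
\end{equation}
We denote by $\Delta$ the modified diagonal in $\overline Z^3$ with base point $o$.
It is the diagonal, minus the three curves of type $(x,x,o)$, plus the three curves of type $(x,o,o)$.
The next computation follows Darmon--Rotger \cite[Section 3]{DR}.

\begin{lemma}\label{lem:formula}
The class $[\xi]$ lies in $H^1_\dR(\overline Z)$, and
\[
\AJ(\Delta)(\omega_1\otimes\omega_2\otimes\omega_3)=\pm\pair{Q(\varphi)^{-1}[\xi]}{\omega_3}.
\]
\end{lemma}

\begin{proof}
The operator $Q(\varphi)$ is invertible on $H^1_\dR(\overline Z)$ by weights.
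Changing $h_1$ or $h_2$ by a constant changes $Q(\varphi)^{-1}[\xi]$ by a holomorphic class, which is orthogonal to $\omega_3$.
Hence we may use any lifts $\widetilde\omega_1,\widetilde\omega_2\in H^1_\fp(\overline Z,1)$, and we take those vanishing at $o$.
The lift $\widetilde\omega_3\in H^1_\fp(\overline Z,0)$ vanishes at $o$ automatically.
In Fact \ref{fact:fp} (ii), only the diagonal contributes, and it gives $\mathrm{tr}(\widetilde\omega_1\cup\widetilde\omega_2\cup\widetilde\omega_3)$.
Since $\Fil^2R\Gamma_\dR(\overline Z)=0$, we have $\widetilde\omega_1\cup\widetilde\omega_2=\iota(x)$ for some $x\in H^1_\dR(\overline Z)$.
Restricting to $Z$ gives $Q(\varphi)x=[\xi]$ by (iii).
The formula follows from (i).
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $\pi\colon\overline Z\to X$ be a non-constant morphism of curves over $\overline\QQ_p$.
If $\Cer(X)$ is torsion and the $\omega_i$ are pulled back from $X$, then $\AJ(\Delta)(\omega_1\otimes\omega_2\otimes\omega_3)=0$.
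\end{lemma}

\begin{proof}
Enlarge $F$ so that everything is defined over it.
The Jacobian $J$ of $X$ has good reduction, being a quotient of that of $\overline Z$.
Put $\omega=\omega_1\wedge\omega_2\wedge\omega_3\in\Fil^3H^3_\dR(J)$.
An algebraically trivial $1$-cycle is a sum of cycles $\Theta_*D$, where $\Theta$ is a correspondence from a curve and $D$ is a divisor of degree zero.
Since $\Theta^*\omega\in\Fil^2H^1_\dR=0$, we have $\AJ(\Theta_*D)(\omega)=0$.

Let $\sigma\colon\overline Z^3\to J$ be the sum map with base point $\pi(o)$.
Then
\[
(1-[-1]_*)\sigma_*\Delta=\deg(\pi)\,([3]_*-3[2]_*+3)\Cer(X).
\]
The image of the right side under $\AJ$ vanishes on $\omega$.
Since $[-1]^*\omega=-\omega$ and $\Delta$ is symmetric, the left side gives $12\,\AJ(\Delta)(\omega_1\otimes\omega_2\otimes\omega_3)$.
\end{proof}

\subsection{Difference module}

A \emph{difference module} over $\CC(x)=\CC(x_1,\ldots,x_m)$ is a finite-dimensional vector space with an action of $\ZZ^m$, semilinear for the translations of $x$.
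For $c\in\TT$, let $\mathbf1_c$ be the rank one module on whose basis $a\in\ZZ^m$ acts by $c^a$.
Difference modules form a Tannakian category over $\CC$.
By \cite{De90} and Chevalley's theorem, duals and tensor products of semisimple objects are semisimple.

We write $\Dsh(\TT)=\CC[x]\langle t^a:a\in\ZZ^m\rangle$, where $x_j=-t_j\partial/\partial t_j$.
If $G$ is a holonomic $\Dsh(\TT)$-module, its \emph{Mellin transform} $G\otimes_{\CC[x]}\CC(x)$ is a difference module \cite{LoSa}.
Translating $G$ by $c^{\pm1}$ corresponds to tensoring with $\mathbf1_c$.

Suppose that $G$ is simple with non-zero Mellin transform $H$.
Then $G$ is torsion-free over $\CC[x]$, and every non-zero $\Dsh(\TT)$-submodule of $H$ meets $G$ and so contains it.
Hence $H$ is simple and determines $G$.

Throughout the paper, we put
\[
V=\{(a_1,a_2,a_3)\in(\ZZ^m)^3:a_1+a_2+a_3=0\}.
\]
Let $\KK$ be the function field of $V_\CC$, with generic point $(\lambda_1,\lambda_2,\lambda_3)$.

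\begin{lemma}\label{lem:simple}
Let $H_1,H_2,H_3$ be simple difference modules over $\CC(x)$.
Assume that no $c\neq1$ satisfies $H_i\otimes\mathbf1_c\simeq H_i$ for all $i$.
Then $H_1(\lambda_1)\otimes H_2(\lambda_2)\otimes H_3(\lambda_3)$ is a simple difference module over $\KK$.
\end{lemma}

\begin{proof}
We first show that $B(x)\otimes B'(y)$ is simple if $B$ and $B'$ are.
Specializing $y$ shows that $B$ remains simple over the constant field $\CC(y)$, with only scalar endomorphisms.
Hence a subspace stable under the first copy of $\ZZ^m$ is $B\otimes B''$ for a $\CC(y)$-subspace $B''\subset B'$.
Stability under the second copy forces $B''=0$ or $B'$.

In particular, each $H_i(\lambda_i)$ is simple and their tensor product is semisimple.
It remains to compute its endomorphisms.
Let $B_i$ be simple summands of $H_i^*\otimes H_i$ such that $\bigotimes_iB_i(\lambda_i)$ has a non-zero invariant vector.
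Then
\[
B_1(x)\otimes B_2(y)\simeq B_3^*(-x-y),
\]
since both sides are simple.
Specializing $y$ to a general point shows that $B_2$ has rank one, and by symmetry so do $B_1$ and $B_3$.
It also shows that $B_1$ is isomorphic to all its translates.

The cocycle defining $B_1$ has a class in
\[
H^1(\ZZ^m,\CC(x)^\times/\CC^\times)=\bigoplus_oH^1(\ZZ^m,\ZZ[o]),
\]
where $o$ runs over the $\ZZ^m$-orbits of irreducible hypersurfaces.
This class is translation invariant and has finite support.
Each $o$ has infinitely many translates, so the class is zero.
Thus $B_1\simeq\mathbf1_{c_1}$, and similarly $B_i\simeq\mathbf1_{c_i}$.
A rational eigenfunction of all lattice translations is constant, so $c_1=c_2=c_3$.
By assumption this element is $1$.
Since $\mathbf1_1$ occurs once in each $H_i^*\otimes H_i$, all endomorphisms are scalar.
\end{proof}

\section{Twisted triple product}\label{sect:triple}

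We now construct the space which contains the Abel--Jacobi invariant, and study it for generic exponents.

\subsection{Twisted de Rham cohomology}

Let $Y$ be an affine complex curve and $t=(t_1,\ldots,t_m)\colon Y\to\TT$ a finite morphism with $t_1$ non-constant.
Let $\Gamma$ be a finite group of automorphisms of $Y$ preserving $t$, such that $Y/\Gamma\to t(Y)$ is birational.
Put $A=\calO(Y)$, $\Omega=\Omega^1(Y)$ and $S=\overline Y\setminus Y$.
For $s\in S$, the vector $e_s=\ord_s(t)\in\ZZ^m$ is non-zero, and $\sum_se_s=0$.

Let $\lambda$ have coordinates in a field extension of a field of definition.
Extending scalars, we set
\[
\nabla_\lambda=d+\sum_j\lambda^{(j)}\frac{dt_j}{t_j},\qquad H_\lambda=\Omega/\nabla_\lambda A.
\]
We call $\lambda$ \emph{non-resonant} if $\lambda\cdot e_s\notin\ZZ$ for all $s$.
In this case $\nabla_\lambda$ is injective, and each $\xi\in\Omega$ has a unique primitive $h_s$ in the formal Laurent series at $s$.
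Moreover, for a large $M$ independent of $\lambda$, the space $H_\lambda$ is the cokernel of
\begin{equation}\label{eq:finite}
\nabla_\lambda\colon H^0(\overline Y,\calO(MS))\to H^0(\overline Y,\Omega^1((M+1)S)).
\end{equation}
The formula $\pair\xi\zeta=\sum_s\Res_s(h_s\zeta)$ defines the perfect $\Gamma$-invariant duality pairing $H_\lambda\times H_{-\lambda}$ (see \cite[II.6]{De70}).

For a primitive idempotent $\eps\in\CC[\Gamma]$ and a variable $x$, put
\[
G_\eps=\eps\Omega[x]/\nabla_x\eps A[x].
\]
Here $t^a$ acts by $\omega(x)\mapsto t^a\omega(x+a)$.
This is the summand cut out by $\eps$ of the direct image $t_+\calO_Y$.
Since $t$ is finite, $t_+\calO_Y$ is the minimal extension of the local system on an open subset of $t(Y)$ given by the regular representation of $\Gamma$ (see \cite[Section 3.4]{HTT}).
Hence $G_\eps$ is a simple holonomic module with support $t(Y)$.
Its Mellin transform is $\eps H_x$.
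Comparing degrees in $x$ shows that $\eps\Omega\to G_\eps$ is injective.

For $\alpha\in\RR^m$, we define the finite-dimensional space
\[
\Omega_\eps(\alpha)=\{\omega\in\eps\Omega:\ord_s\omega+\alpha\cdot e_s>-1\text{ for all }s\in S\}.
\]
It is locally constant in $\alpha$ outside the \emph{walls} $\alpha\cdot e_s\in\ZZ$.
For rational $\alpha$, the inequalities say that $t^\alpha\omega$ is holomorphic on the compactification of a cover where it is single-valued.

\begin{lemma}\label{lem:nonexact}
A non-zero $\omega\in\Omega_\eps(\alpha)$ has non-zero image in $H_x$.
\end{lemma}

\begin{proof}
If $\omega=\nabla_xg$, then $\ord_sg=\ord_s\omega+1>-\alpha\cdot e_s$.
Summing over $S$ gives $\sum_s\ord_sg>0$, although $g$ is regular on $Y$.
\end{proof}

\subsection{Admissible datum}

A \emph{datum} consists of $Y,t,\Gamma$ as above and primitive idempotents $\eps_1,\eps_2,\eps_3$.
We abbreviate $\eps_iA$, $\eps_i\Omega$, $G_{\eps_i}$ and $\Omega_{\eps_i}(\alpha)$ to $A_i$, $\Omega_i$, $G_i$ and $\Omega_i(\alpha)$.

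\begin{definition}
A datum is \emph{admissible} if the following conditions hold.
\begin{enumerate}[({A}1)]
\item There are $g_i\in A_i$ with $\sum_{\gamma\in\Gamma}\gamma(g_1g_2g_3)\neq0$.
\item Either $Y/\Gamma\not\simeq\Gm$, or for each $i$ the stabilizer of some point of $Y$ acts non-trivially on $\CC[\Gamma]\eps_i$.
\item No translation $c\in\TT\setminus\{1\}$ fixes the isomorphism classes of all the $G_i$.
\item There is $\alpha\in V_\RR$ with $\Omega_i(\alpha_i)\neq0$ for all $i$.
\end{enumerate}
\end{definition}

The \emph{conjugate} datum is obtained by conjugating the coefficients of all the $\eps_i$.
This replaces the three local systems by their complex conjugates.
It preserves (A2) and (A3), and also (A1), which can be checked on a general fiber of $Y\to Y/\Gamma$.

\begin{lemma}\label{lem:conjugate}
If a datum satisfies \textup{(A1)--(A3)}, then it or its conjugate is admissible.
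\end{lemma}

\begin{proof}
Let $\eps$ be one of the $\eps_i$ or $\overline\eps_i$.
Put $W=\CC[\Gamma]\eps$ and $h_\eps(\alpha)=\dim\Omega_\eps(\alpha)$.
Let $g$ be the genus of $\overline Y/\Gamma$.
For non-resonant rational $\alpha$, the Chevalley--Weil formula \cite{CW} reads
\[
h_\eps(\alpha)=(g-1)\dim W+\sum_{b\in\overline Y/\Gamma}\mathrm{age}_b(\alpha).
\]
Here $\mathrm{age}_b$ is the sum of the numbers $\theta\in[0,1)$ such that $e^{2\pi i\theta}$ is an eigenvalue of the local monodromy at $b$ of the corresponding local system twisted by $t^\alpha$.
For $b\in S/\Gamma$, its mean over $\alpha\in(\RR/\ZZ)^m$ is $\dim W/2$.
For the other $b$, it is independent of $\alpha$.
Putting $\chi=2g-2+|S/\Gamma|\geq0$, we obtain
\[
\int h_\eps=\frac\chi2\dim W+\sum_{b\in Y/\Gamma}\mathrm{age}_b,\qquad
h_\eps(\alpha)+h_{\overline\eps}(-\alpha)=\chi\dim W+\sum_{b\in Y/\Gamma}\mathrm{codim}\,W^{\Gamma_b}.
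\]
Both are positive by (A2).
Thus the open sets $O_\eps=\{h_\eps>0\}\subset(\RR/\ZZ)^m$ are non-empty, and $\vol(O_\eps)+\vol(O_{\overline\eps})\geq1$.

Conjugating if necessary, we may assume $\sum_i\vol(O_{\eps_i})\geq3/2$.
Kneser's inequality \cite{Kn} states that $\vol(O+O')\geq\min(1,\vol(O)+\vol(O'))$ for non-empty open sets in a compact torus.
Hence $O_{\eps_1}+O_{\eps_2}$ meets $-O_{\eps_3}$, which is (A4).
\end{proof}

\subsection{Triple product}

We fix an admissible datum until the end of Section \ref{sect:density}.
Let $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ have non-resonant components and sum zero.

\begin{definition}
We denote by $E_\lambda$ the space of pairs $(\tau,c)$, where $c$ is a scalar and $\tau$ is a trilinear form on $\Omega_1\times\Omega_2\times\Omega_3$ satisfying
\begin{equation}\label{eq:Leibniz}
\begin{aligned}
\tau(\nabla_{\lambda_1}g_1,\eta,\zeta)&=c\pair{g_1\eta}\zeta,\\
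\tau(\xi,\nabla_{\lambda_2}g_2,\zeta)&=-c\pair{g_2\xi}\zeta,\\
\tau(\xi,\eta,\nabla_{\lambda_3}g_3)&=0
\end{aligned}
\end{equation}
for $g_i\in A_i$.
For $\alpha\in V_\RR$, let $\calF(\alpha,\lambda)\subset E_\lambda$ be the subspace where $\tau$ vanishes on $\prod_i\Omega_i(\alpha_i)$.
\end{definition}

The rules \eqref{eq:Leibniz} are compatible, since $g_1\nabla g_2+g_2\nabla g_1=\nabla(g_1g_2)$.
Hence $c$ is a non-zero functional on $E_\lambda$, with kernel
\[
E_\lambda^0=(\eps_1H_{\lambda_1}\otimes\eps_2H_{\lambda_2}\otimes\eps_3H_{\lambda_3})^*.
\]
For $a\in V$, precomposition with the multiplications by $t^{a_i}$ gives a \emph{shift} $E_\lambda\simeq E_{\lambda+a}$.
It sends $\calF(\alpha,\lambda)$ onto $\calF(\alpha+a,\lambda+a)$.

\begin{theorem}\label{thm:generic}
At the generic point $\lambda\in V_\KK$, we have $\bigcap_{\alpha\in V_\RR}\calF(\alpha,\lambda)=0$.
\end{theorem}

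\begin{proof}
The shifts make $E_\lambda$ a difference module, and the intersection $N$ is a submodule.
By (A4) and Lemma \ref{lem:nonexact}, each $\eps_iH_x$ is non-zero and $N$ does not contain $E^0_\lambda$.
By (A3) and Lemma \ref{lem:simple}, $E^0_\lambda$ is simple.
Thus $N\cap E_\lambda^0=0$.
If $N\neq0$, it contains a unique element $(\tau,1)$, which is invariant under the shifts.
We shall show that no such invariant element exists.

Let $\eps$ be the image of $\eps_3$ under $\gamma\mapsto\gamma^{-1}$.
Consider $G=G_\eps$ with variable $\nu=\lambda_1+\lambda_2$.
Its Mellin transform is dual to $\eps_3H_{\lambda_3}$, hence non-zero.
Put
\[
M=G\otimes_{\CC[\nu]}\KK,\qquad M_0=G[\lambda_1]\subset M.
\]
Define a $\CC[\lambda_1,\lambda_2]$-linear map
\[
\Psi\colon(\Omega_1\otimes\Omega_2)[\lambda_1,\lambda_2]\to M,\qquad\pair{\Psi(\xi\otimes\eta)}\zeta=\tau(\xi,\eta,\zeta).
\]
The invariance of $\tau$ says that $\Psi$ is $\Dsh(\TT\times\TT)$-linear.
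Here $t^a\otimes t^b$ acts on $M_0$ by $t^{a+b}$ on the coefficients and by $\lambda_1\mapsto\lambda_1+a$.
By \eqref{eq:Leibniz},
\begin{equation}\label{eq:Psi}
\Psi(\nabla_{\lambda_1}g\otimes\eta)=[\eps(g\eta)]\in G,
\end{equation}
and similarly in the second factor.
In particular $\Psi\neq0$, by (A1) and the injectivity of $\eps\Omega\to G$.

The map $\Psi$ induces $G_1\boxtimes G_2\to M/M_0$.
The source is simple with non-zero Mellin transform, and the target is torsion over $\CC[\lambda_1,\lambda_2]$.
Hence this map is zero, and $\Psi$ takes values in $G[\lambda_1]$.

Write $\lambda_1=(x_1,\ldots,x_m)$.
The module $\Omega_1\otimes\Omega_2$ is finitely generated over $\calO(\TT\times\TT)$, whose action does not increase the degree in $x_1$.
Hence the elements $\Psi(\xi\otimes\eta)$ have a maximal degree $D$ in $x_1$.
Let $\Psi_D(\xi\otimes\eta)\in G[x_2,\ldots,x_m]$ be the coefficient of $x_1^D$.
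The coefficient of $x_1^{D+1}$ in \eqref{eq:Psi} gives
\[
\Psi_D(g\,dt_1/t_1\otimes\eta)=0\qquad(g\in A_1).
\]
Take a non-zero polynomial $\beta$ with $\beta(t_1)\Omega\subset A\,dt_1$.
Since $\Psi_D(t_1\xi\otimes\eta)=t_1\Psi_D(\xi\otimes\eta)$, the image of $\Psi_D$ is killed by $\beta(t_1)$.
But $\beta(t_1)$ is injective on $G$, because $G$ is simple and $t_1$ is non-constant on its support.
Thus $\Psi_D=0$, a contradiction.
\end{proof}

Fix forms giving bases of the $\eps_iH_{\lambda_i}$ at the generic point.
The values of $\tau$ on them, together with $c$, are coordinates on $E_\lambda$.
By \eqref{eq:finite} and Theorem \ref{thm:generic}, there is a proper algebraic subset $\calZ$ of the space of $\lambda$ with the following properties at non-resonant $\lambda\notin\calZ$.
\begin{itemize}
\item These are still coordinates, and each $\tau(\xi,\eta,\zeta)$ is a linear form in them whose coefficients are rational functions regular at $\lambda$.
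\item The intersection of the $\calF(\alpha,\lambda)$, over all $\alpha$ outside the walls, is zero.
\end{itemize}
For the second property, note that finitely many triples of forms suffice in Theorem \ref{thm:generic}, and that the inequalities defining $\Omega_i(\alpha_i)$ are open in $\alpha$.

\section{Frobenius structure}\label{sect:frob}

In this section, we let Frobenius act on the spaces $E_\lambda$ and relate its fixed vectors to Ceresa cycles.

The datum and $\calZ$ are defined over a finitely generated field $k_0$.
We call a prime $p\nmid|\Gamma|$ \emph{good} if, for some embedding $k_0\subset\QQ_p$, the curve $\overline Y$ has a smooth projective model over $\ZZ_p$ with $\Gamma$-action, in which $S$ consists of disjoint sections and the $t_j$ are units on their complement $\calY$.
By Cassels's theorem \cite{Ca}, a finitely generated subring of $\CC$ embeds in $\ZZ_p$ for infinitely many $p$.
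Spreading out and adjoining roots of unity, we obtain infinitely many good primes congruent to $1$ modulo any given integer.
We fix a good prime $p$ and an embedding $\overline k_0\subset\overline\QQ_p$.

\subsection{Overconvergent forms}

Choose an integral local parameter $z$ along each $s\in S$.
For $\rho<1$ in $p^\QQ$, let $Y_\rho$ be the complement in $\overline Y^{\mathrm{an}}$ of the discs $|z|<\rho$.
Put $A^\dagger=\bigcup_\rho\calO(Y_\rho)$ and $\Omega^\dagger=\bigcup_\rho\Omega^1(Y_\rho)$.

There is a $\Gamma$-equivariant overconvergent lift $\varphi$ of Frobenius on $\calY$.
In fact, embed $\calY$ equivariantly in a linear representation of $\Gamma$, and average the coordinatewise $p$-th power map over $\Gamma$.
The total space of an equivariant complement to the tangent bundle of $\calY$ maps to the representation, and this map is \'etale along the zero section.
The weak completion of $\calO(\calY)$ is henselian along $p$ \cite{Et}.
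Hence the averaged map lifts uniquely to this total space, and we project it to $\calY$.

Put $w_j=\varphi(t_j)/t_j^p$, which is congruent to $1$ modulo $p$.
For $\rho$ near $1$, the binomial series $w^\lambda$ is a continuous function of $\lambda\in\ZZ_p^m$ with values in $\calO(Y_\rho)$.
The operator $\varphi_\lambda=w^\lambda\varphi^*$ satisfies $\nabla_{p\lambda}\varphi_\lambda=\varphi_\lambda\nabla_\lambda$.

For $N\geq1$, we define a compact set of non-Liouville exponents by
\[
D_N=\{\lambda\in\ZZ_p^m:v_p(\lambda\cdot e_s+l)\leq N(1+\sqrt{|l|})\text{ for all }s\in S,\ l\in\ZZ\}.
\]
The union $D=\bigcup_ND_N$ has full measure, is stable under $\ZZ^m$, and contains the non-resonant points of $\ZZ_{(p)}^m$.
We have $pD_N\subset D_{N+1}$, and $\lambda\in D$ if $p\lambda\in D$.
Put $\calD_N=V_{\ZZ_p}\cap D_N^3$ and $\calD=\bigcup_N\calD_N$.

\begin{lemma}\label{lem:reduction}
Fix $N$ and $\rho<\rho'<1$.
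For $\lambda\in D_N$ and $\omega\in\Omega^1(Y_\rho)$, we can write $\omega=\eta+\nabla_\lambda g$, where $\eta$ lies in a fixed finite-dimensional subspace of $\Omega$, $g\in\calO(Y_{\rho'})$, and both depend continuously on $(\lambda,\omega)$.
\end{lemma}

\begin{proof}
At $s$, write $t_j$ as a constant times $z^{e_{s,j}}u_j$ with $u_j\in1+z\ZZ_p[[z]]$.
Then $\nabla_\lambda=u^{-\lambda}(d+(\lambda\cdot e_s)dz/z)u^\lambda$.
Expand $u^\lambda\omega=\sum_la_lz^l\,dz/z$ on $\rho\leq|z|<1$, and put
\[
h_s=u^{-\lambda}\sum_l\frac{a_lz^l}{l+\lambda\cdot e_s}.
\]
The inverses of the denominators grow subexponentially, uniformly on $D_N$.
Hence $h_s$ is a primitive of $\omega$ on the circle $|z|=\rho'$, continuous in $(\lambda,\omega)$.

Choose $M$ with $H^1(\overline Y,\calO(MS))=0$, and cover $\overline Y^{\mathrm{an}}$ by $Y_{\rho'}$ and the discs $|z|\leq\rho'$.
We find $g\in\calO(Y_{\rho'})$ such that each $g-h_s$ extends to the disc with a pole of order at most $M$ at $s$.
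A continuous surjection of $\QQ_p$-Banach spaces has a continuous linear section, so $g$ can be chosen continuously.
Then $\omega-\nabla_\lambda g$ extends to a section of $\Omega^1((M+1)S)$ on $\overline Y$.
\end{proof}

Let $\lambda\in D$.
If $g\in A^\dagger$ and $\nabla_\lambda g$ is algebraic, the local expansions show that $g$ is algebraic.
Hence $H_\lambda\simeq\Omega^\dagger/\nabla_\lambda A^\dagger$.
The pairing is given on $\Omega^\dagger$ by the same formula, with residues on annuli.
Since $\varphi$ has degree $p$ on these annuli,
\begin{equation}\label{eq:pairing}
\pair{\varphi_\lambda\xi}{\varphi_{-\lambda}\zeta}=p\pair\xi\zeta.
\end{equation}

Now let $\lambda\in\calD$.
Each $(\tau,c)\in E_\lambda$ extends uniquely to overconvergent forms, subject to \eqref{eq:Leibniz}.
If $\omega_i=\eta_i+\nabla g_i$ with $\eta_i\in\Omega_i$ and $g_i\in\eps_iA^\dagger$, the extension is
\begin{equation}\label{eq:extension}
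\tau(\omega_1,\omega_2,\omega_3)=\tau(\eta_1,\eta_2,\eta_3)+c\pair{g_1\omega_2-g_2\eta_1}{\eta_3}.
\end{equation}
By \eqref{eq:pairing}, we can define
\[
\Phi\colon E_{p\lambda}\to E_\lambda,\qquad
(\tau,c)\mapsto\bigl(p^{-1}\tau(\varphi_{\lambda_1}\cdot,\varphi_{\lambda_2}\cdot,\varphi_{\lambda_3}\cdot),\,c\bigr).
\]

\begin{proposition}\label{prop:Frobenius}
The map $\Phi$ is bijective and intertwines the shifts by $pa$ and $a$.
Its matrix is continuous on $\{\lambda\in\calD_N:\lambda,p\lambda\notin\calZ\}$ for each $N$.
\end{proposition}

\begin{proof}
By \eqref{eq:pairing}, $\varphi_{\lambda_i}$ is injective on cohomology, and the dimensions agree by \eqref{eq:finite}.
The assertion on shifts follows from $\varphi(t^a)=t^{pa}w^a$.
For continuity, apply Lemma \ref{lem:reduction} and $\eps_i$ to the images under $\varphi_{\lambda_i}$ of the fixed basis forms, and use \eqref{eq:extension}.
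The pairing there is continuous because the local primitives are.
\end{proof}

\subsection{Rational exponents}

Consider the solenoid
\[
\Sigma=(V_\RR\times V_{\ZZ_p})/V,
\]
where $V$ is embedded diagonally.
Multiplication by $p$ is an automorphism of $\Sigma$.
If $x$ is the class of $(\alpha,\lambda)$ with $\lambda\in\calD$, the shifts allow us to put $E_x=E_\lambda$ and $\calF_x=\calF(\alpha,\lambda)$.
We obtain isomorphisms $\Phi\colon E_{px}\to E_x$.

The group $V_{\ZZ_{(p)}}/V$ embeds diagonally in $\Sigma$, and its points are periodic under $p$.
Fix compatible roots $t^\mu$ $(\mu\in\QQ^m)$ in an algebraic closure of $\CC(Y)$.
For such a point $x$, represented by $\lambda$, let $X_x$ be the projective curve whose function field is generated by $t_1,\ldots,t_m$ and the spaces $t^{\lambda_i}A_i$.

\begin{proposition}\label{prop:special}
Suppose that $\lambda\in V_{\ZZ_{(p)}}$ has non-resonant components.
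There is a unique $\mathbf e_x=(\tau,1)\in E_x$ fixed by a power of $\Phi$, and $\Phi\mathbf e_{px}=\mathbf e_x$.
If $\Cer(X_x)$ is torsion, then $\mathbf e_x\in\calF_x$.
\end{proposition}

\begin{proof}
Let $d$ be a common denominator of $\lambda$, prime to $p$.
The equations $u_j^d=t_j$ define a finite \'etale cover of $\calY$, possibly disconnected.
It has a smooth compactification over $\ZZ_p$ by Abhyankar's lemma.
Its de Rham complex is the sum of the complexes $\nabla_\mu$ for $\mu\in d^{-1}\ZZ^m/\ZZ^m$.
The Frobenius lift $u_j\mapsto u_j^pw_j^{1/d}$ induces the maps $\varphi_\mu$.

Pass to an unramified extension with residue field $\mathbb F_q$, where $q=p^k\equiv1\pmod d$, over which the components are geometrically connected and have sections.
Let $Z$ be the component corresponding to our choice of roots.
In the rest of the proof, $\varphi$ denotes the $k$-th power of the Frobenius lift.
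For non-resonant $\mu$, the forms $t^\mu\xi$ have no residues on $\overline Z$.
The cup product of $t^\mu\xi$ and $t^{-\mu}\zeta$ is $\pm\deg(Z/Y)\pair\xi\zeta$.
Thus $H_\mu$ embeds in $H^1_\dR(\overline Z)$, compatibly with $\varphi$.

It follows that the eigenvalues of $\Phi^k$ on $E_x^0$ have complex absolute value $q^{1/2}$.
This proves the existence and uniqueness of $\mathbf e_x$, and hence $\Phi\mathbf e_{px}=\mathbf e_x$.
The invariance means
\[
\tau(\varphi\xi,\varphi\eta,\zeta)=\tau(\xi,\eta,q\varphi^{-1}\zeta)\qquad(\zeta\in\eps_3H_{\lambda_3}).
\]

Take $\omega_i\in\Omega_i(\lambda_i)$, and identify it with the holomorphic form $t^{\lambda_i}\omega_i$ on $\overline Z$.
Use the notation of Lemma \ref{lem:formula}.
Since $P(\varphi)$ kills $H_{\lambda_i}$, we can choose $h_i\in t^{\lambda_i}\eps_iA^\dagger$.
Then \eqref{eq:xi} and \eqref{eq:Leibniz} give
\[
\pair\xi\zeta=\tau\bigl(Q(\varphi\otimes\varphi)(\omega_1\otimes\omega_2),\zeta\bigr)
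=\tau\bigl(\omega_1,\omega_2,Q(q\varphi^{-1})\zeta\bigr).
\]
Take $\zeta=Q(q\varphi^{-1})^{-1}[\omega_3]$, which exists by weights.
Since $\varphi$ is adjoint to $q\varphi^{-1}$, Lemma \ref{lem:formula} yields
\[
\AJ(\Delta)(\omega_1\otimes\omega_2\otimes\omega_3)=\pm\deg(Z/Y)\,\tau(\omega_1,\omega_2,\omega_3).
\]
The three forms lie in $\overline k_0(X_x)\,dt_1$ after extension of scalars, so they are pulled back from holomorphic forms on $X_x$.
The last assertion follows from Lemma \ref{lem:criterion}.
\end{proof}

\section{Density of exponents}\label{sect:density}

We shall show that the condition in Proposition \ref{prop:special} can hold along a whole orbit only for a negligible set of exponents.

The character group of $\Sigma$ is $\mathrm{Hom}(V,\ZZ[1/p])$.
No non-trivial character is periodic under $p$.
Hence multiplication by $p$ is ergodic for the Haar probability measure.
Whenever $E_x$ is defined, we put
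\[
\calP_J(x)=\{v\in E_x:\Phi^jv\in\calF_{p^{-j}x}\text{ for }0\leq j\leq J\},\qquad
\calP(x)=\bigcap_{J\geq0}\calP_J(x).
\]

\begin{proposition}\label{prop:Hopf}
We have $\calP(x)=0$ for almost every $x\in\Sigma$.
\end{proposition}

\begin{proof}
By definition, $\Phi\calP(px)\subset\calP(x)$.
By invariance of the measure and ergodicity, $\dim\calP(x)$ is constant almost everywhere.
Hence $\Phi\calP(px)=\calP(x)$ almost everywhere.

For $u\in V_\RR$, write $x+u$ for the class of $(\alpha+u,\lambda)$.
The space $E$ and the maps $\Phi$ at $x+u$ are the same as at $x$.
Let $r(x)\in[0,\infty]$ be the supremum of the $r$ such that $\calP(x+u)=\calP(x)$ for almost every $u$ with $|u|<r$.
By Fubini's theorem, for almost every $x$, the two almost sure properties above hold at $x$ and at almost every $x+u$.
We may also assume that no $p^{-j}x$ lies over a wall.

Choose $J$ with $\calP_J(x)=\calP(x)$.
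For small $u$, we have
\[
\calP(x+u)\subset\calP_J(x+u)=\calP_J(x)=\calP(x).
\]
Comparing dimensions gives $r(x)>0$.
Since $p(x+u)=px+pu$, we also have $r(px)=p\,r(x)$ almost everywhere.
The distribution of $r$ is therefore a probability measure on $(0,\infty]$ invariant under multiplication by $p$.
It must be concentrated at $\infty$.

Thus, for almost every $x$, the space $\calP(x)$ lies in $\calF(\alpha+u,\lambda)$ for almost every $u\in V_\RR$.
By local constancy, it lies in $\calF(\alpha',\lambda)$ for every $\alpha'$ outside the walls.
This intersection is zero for $\lambda\notin\calZ$.
\end{proof}

A sequence of finite subgroups $\Lambda_n\subset(\RR/\ZZ)^m$ is \emph{generic} if each non-trivial character is trivial on only finitely many of them.
If the orders are prime to $p$, we regard
\[
\widetilde\Lambda_n=\{(\lambda_1,\lambda_2,\lambda_3)\in\Lambda_n^3:\lambda_1+\lambda_2+\lambda_3=0\}
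\]
as a subgroup of $\Sigma$.

\begin{theorem}\label{thm:density}
Let $(\Lambda_n)$ be a generic sequence of groups of order prime to $p$.
The proportion of $x\in\widetilde\Lambda_n$ such that $\Cer(X_{p^jx})$ is torsion for all $j\geq0$ tends to zero.
\end{theorem}

\begin{proof}
A $p$-power multiple of any character of $\Sigma$ factors through $V_\RR/V$, and $p$ is invertible on $\widetilde\Lambda_n$.
By Weyl's criterion, the groups $\widetilde\Lambda_n$ equidistribute in $\Sigma$.

Fix $\delta>0$.
By Proposition \ref{prop:Hopf}, there is $J$ such that $\{\calP_J\neq0\}$ has measure less than $\delta$.
Let $\Pi\subset V_\RR$ be a closed fundamental parallelepiped for $V$.
Let $B_N$ be the set of $(\alpha,\lambda)\in\Pi\times\calD_N$ for which one of the following holds:
\begin{itemize}
\item for some $0\leq j\leq J$, the point $p^j\alpha$ lies on a wall or $p^j\lambda\in\calZ$;
\item $\calP_J(p^J\alpha,p^J\lambda)\neq0$.
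\end{itemize}
Away from the first condition, $\calP_J$ is the kernel of a matrix which is continuous on $\Pi\times\calD_N$, by Proposition \ref{prop:Frobenius}.
Hence $B_N$ is compact.
Its image in $\Sigma$ has measure less than $\delta$, so it contains a proportion at most $\delta+o(1)$ of $\widetilde\Lambda_n$.

Represent each $x\in\widetilde\Lambda_n$ by some $\lambda\in\Pi\cap V_{\ZZ_{(p)}}$.
Suppose that $\lambda\in\calD_N$ and that all $\Cer(X_{p^jx})$ are torsion.
By Proposition \ref{prop:special}, $\mathbf e_{p^Jx}$ is a non-zero vector of $\calP_J(p^Jx)$.
Hence $(\lambda,\lambda)\in B_N$.

It remains to estimate the proportion of $x$ with $\lambda\notin\calD_N$.
Fix $i$ and $s$.
The number $\kappa=\lambda_i\cdot e_s$ is bounded by a constant $C$ depending only on $\Pi$ and $e_s$.
Its class modulo $\ZZ$ is uniformly distributed in a cyclic group of order $d$ prime to $p$, and $d\to\infty$ by genericity.
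Thus $\kappa=a/d$ with $|a|\leq Cd$, and each $a$ occurs with probability at most $1/d$.

If $v_p(a+ld)>N(1+\sqrt{|l|})$, then either $a+ld=0$ or $p^{\sqrt{|l|}}\leq d(C+|l|)$.
In both cases $|l|=O((\log d)^2)$.
For a fixed $l$, there are at most $1+(2Cd+1)p^{-N(1+\sqrt{|l|})}$ such $a$.
The proportion in question is therefore
\[
O\Bigl(\frac{(\log d)^2}d\Bigr)+O\Bigl(\sum_{l\in\ZZ}p^{-N(1+\sqrt{|l|})}\Bigr),
\]
with constants independent of $N$.
Letting $n\to\infty$, then $N\to\infty$, and then $\delta\to0$, we obtain the theorem.
\end{proof}

\section{Application to Kummer covers}\label{sect:appl}

Finally, we reduce the theorems in the introduction to Theorem \ref{thm:density}.

Put $K=\CC(U)$ and $L=\calO(U)^\times/\CC^\times$, which is a lattice.
Lift $L$ to $\calO(U)^\times$ and choose compatible roots in $\overline K$.
Each $\chi\in L_\QQ/L$ determines a $K$-line $K_\chi\subset\overline K$.
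By Kummer theory, the Kummer covers of $U$ correspond bijectively to the finite subgroups $\Lambda\subset L_\QQ/L$.
The cover $X_\Lambda$ has function field $K_\Lambda=\bigoplus_{\chi\in\Lambda}K_\chi$.

Let $R\subset L_\RR/L$ be a closed subgroup of dimension $m\geq1$.
Write $R=R^0\oplus R_f$, where $R_f$ is finite and $R^0=(L_0)_\RR/L_0$ for a saturated sublattice $L_0\subset L$.
We call $R$ \emph{large} if $m\geq2$, or if $m=1$ and $[K_{R_f}:\CC(t)]\geq3$ for a generator $t$ of $L_0$.

\subsection{Construction of a datum}

\begin{lemma}\label{lem:datum}
Suppose that $R$ is large.
There are an admissible datum with $\CC(Y)\subset\overline K$ and elements $\chi_1,\chi_2,\chi_3\in R_f$ of sum zero, such that $t_1,\ldots,t_m$ is a basis of a finite index sublattice of $L_0$ and $A_i\subset K_{\chi_i}$.
\end{lemma}

\begin{proof}
Suppose first that $m\geq2$.
A basis of $L_0$ maps $U$ to $\TT$.
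The closure of the image is not a translate of a subtorus, so its stabilizer in $\TT$ is finite.
Replacing $\TT$ by its quotient, we may assume that the stabilizer is trivial.
Let $Y$ be the normalization of this closed curve, and put $\Gamma=\{1\}$, $\eps_i=1$ and $\chi_i=0$.
Condition (A1) is clear.
Condition (A2) holds because $Y$ has two multiplicatively independent non-constant units, and (A3) follows by considering supports.
This datum is its own conjugate, so Lemma \ref{lem:conjugate} applies.

Suppose now that $m=1$, and put $K'=K_{R_f}$.
With the derivation $d/dt$, the field $K'$ is a differential module over $\CC(t)$ with finite monodromy, hence semisimple.
Let $K'_0$ be the kernel of the trace to $\CC(t)$.
The cubic form $\sum y_j^3$ is non-zero on the hyperplane $\sum y_j=0$ when there are at least three variables.
Hence the trace of the triple product is non-zero on $K'_0$.
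We can choose simple differential submodules $\calV_i\subset K'_0\cap K_{\chi_i}$ such that it is non-zero on $\calV_1\times\calV_2\times\calV_3$.
This forces $\sum\chi_i=0$.

Each $\calV_i$ has non-trivial local monodromy at some point of $\Gm$.
Otherwise $\calV_i=\CC(t)t^\mu$ with $\mu\in\QQ$.
Then $R^0\cap R_f=0$ gives $\mu\in\ZZ$, which contradicts $\calV_i\subset K'_0$.
Consequently, the translations of $\Gm$ fixing the isomorphism classes of all three $\calV_i$ form a finite cyclic group, say of order $\ell$.

By Schur's lemma, an isomorphism for a generator of this group can be normalized to have $\ell$-th power equal to the identity.
Taking invariants gives $\calV_i=\CC(t)\otimes_{\CC(t^\ell)}\calV_i'$, with $\calV'_i\subset\calV_i$ a simple differential module over $\CC(t^\ell)$.
After multiplying $\calV_3'$ by a power of $t$, the trace to $\CC(t^\ell)$ is non-zero on $\calV_1'\calV_2'\calV_3'$.
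No non-trivial translation fixes all the $\calV_i'$, since each of its $\ell$-th roots would fix all the $\calV_i$.

Take $t^\ell$ as the new coordinate.
Let $Y$ be the normalization of $\Gm$ in the Galois closure of $K'/\CC(t^\ell)$, with Galois group $\Gamma$.
The endomorphism algebra of the differential module $\CC(Y)$ is $\CC[\Gamma]$.
Hence $\calV_i'=\eps_i\CC(Y)$ for primitive idempotents $\eps_i$, and we have verified (A1)--(A3).

The line $K_\chi$ is an eigenspace of $\mathrm{Gal}(\CC(Y)/K)$, and its projector is conjugate to that of $K_{-\chi}$.
Thus $\overline\eps_i\CC(Y)\subset K_{-\chi_i}$.
By Lemma \ref{lem:conjugate}, either this datum with the $\chi_i$ or its conjugate with the $-\chi_i$ has the required properties.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proposition}\label{prop:large}
Suppose that $R$ is large.
Let $\Lambda_n\subset R$ be a sequence of finite subgroups such that each proper closed subgroup of $R$ contains only finitely many terms.
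Then $\Cer(X_{\Lambda_n})$ is not torsion for some $n$.
\end{proposition}

\begin{proof}
Assume that all of them are torsion, and take a datum as in Lemma \ref{lem:datum}.
Its coordinates define a surjection $(\RR/\ZZ)^m\times R_f\to R$ with finite kernel.
Let $M_n$ be the inverse image of $\Lambda_n$.
Then $(\mu,\chi)\in M_n$ implies $t^\mu K_\chi\subset K_{\Lambda_n}$.
Each non-trivial character of $(\RR/\ZZ)^m\times R_f$ is trivial on only finitely many $M_n$.
In particular, we may assume that all $M_n$ surject onto $R_f$.

Choose distinct good primes $p_0,\ldots,p_m$ congruent to $1$ modulo $|R_f|$.
We claim that for one of them, say $p$, the projections to $(\RR/\ZZ)^m$ of the prime-to-$p$ parts of the $M_n$ have a generic subsequence.
Otherwise, passing to subsequences successively, we find non-trivial characters $\psi_0,\ldots,\psi_m$ of $(\RR/\ZZ)^m$ such that $\psi_j(M_n)$ is a $p_j$-group for all $j$ and $n$.
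There is an integral relation $\sum a_j\psi_j=0$ with some $a_j\neq0$.
The group $a_j\psi_j(M_n)$ is both a $p_j$-group and of order prime to $p_j$.
Hence $a_j\psi_j$ is trivial on every $M_n$, a contradiction.

Let $M'_n$ be these prime-to-$p$ parts and $\Lambda'_n$ their projections, along the generic subsequence.
The groups $M'_n$ still surject onto $R_f$.
Consider the triples $x=(\lambda_i)\in\widetilde\Lambda'_n$ such that $(\lambda_i,\chi_i)\in M_n'$ for all $i$.
They form a proportion at least $|R_f|^{-2}$ of $\widetilde\Lambda'_n$.
Their set is stable under multiplication by $p$, because $p\chi_i=\chi_i$.
For each such $x$, the curve $X_{\Lambda_n}$ dominates $X_x$, so $\Cer(X_x)$ is torsion.
This contradicts Theorem \ref{thm:density}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that infinitely many $X_\Lambda$ have gonality at least three and torsion Ceresa cycle.
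Closed subgroups of $L_\RR/L$ satisfy the descending chain condition.
Choose a minimal closed subgroup $R$ containing infinitely many of these $\Lambda$.
It has positive dimension, and by Proposition \ref{prop:large} it is not large.
Thus $m=1$ and $[K_{R_f}:\CC(t)]\leq2$.
For every finite $\Lambda\subset R$, the field $K_\Lambda$ is contained in some $K_{R_f}(t^{1/d})$, which has degree at most two over $\CC(t^{1/d})$.
Hence $X_\Lambda$ is dominated by a curve of gonality at most two, and has gonality at most two itself.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Let $U$ be the complement in $C$ of the zeros and poles of $f$.
Since $f$ is not a proper power, it generates a saturated sublattice $L_0\subset L$.
The circle $R=(L_0)_\RR/L_0$ is large because $\deg f\geq3$.
The curves in the tower correspond to its finite subgroups.
If infinitely many of them had torsion Ceresa cycle, they would contradict Proposition \ref{prop:large}.
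\end{proof}

\end{document}
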